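\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\dif}{\,\mathrm{d}}

\title{Every real number $\ge 1$ is a Hilbert-Kunz multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be any prime and $F=\mathbb{Z}/p$. Monsky deduced from a conjecture about the nodal cubic, since proved by Truong, that when $p=2$ some hypersurfaces over $F$ have transcendental Hilbert-Kunz multiplicity. We show that for each $p$ the Hilbert-Kunz multiplicities of power series over $F$ are precisely the real numbers $\ge 1$, and that their $F$-signatures fill out $[0,1]$. If the number can be computed in sublinear space, the power series may be taken to be a polynomial. In particular $\pi$, $\exp(1)$ and all real algebraic numbers $\ge 1$ are Hilbert-Kunz multiplicities of polynomials over $F$, and the multiplicities of such polynomials generate a field of infinite transcendence degree.
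\end{abstract}

\section{The functions $\psi_f$}
\label{s1}

We begin with notation, most of it adapted from \cite{HM,Malg}. Throughout, $F=\mathbb{Z}/p$ and $q$ is a power of $p$. The maximal ideal of a power series ring is $\m$, and $x_+=\max(x,0)$. Ranks and coranks are always those of $F$-linear maps. The \emph{relative rank} of an operator is its rank divided by the dimension of the space on which it acts. An $F[T]$-module is understood to be finite dimensional with $T$ nilpotent, and so is a sum of \emph{blocks} $\delta_a=F[T]/T^a$. On a tensor product, $T$ acts by $T\otimes 1+1\otimes T$.

Suppose $f\ne 0$ is in the maximal ideal of $F[[x_1,\ldots,x_n]]$. Let $V_q(f)$ be the ring $F[[x_1,\ldots,x_n]]/\m^{[q]}$, with $T$ acting as $f$. By \cite{M83} the corank of $T$ is $\mu(f)q^{n-1}+O(q^{n-2})$, where $\mu(f)\ge 1$ is the Hilbert-Kunz multiplicity of $f$. For $0\le j\le q$ let $\psi_f(j/q)$ be the relative rank of $T^j$ on $V_q(f)$. This is well-defined, and extends to a convex non-increasing Lipschitz function on $[0,1]$ whose slope at $0$ is $-\mu(f)$. It is the function $1-\phi_f$ of \cite{Malg,MT}; see also \cite{BST}. Adjoining unused variables changes neither $\psi_f$ nor $\mu(f)$. If $f$ and $g$ are in disjoint sets of variables then $V_q(f+g)=V_q(f)\otimes V_q(g)$ and $\psi_{fg}=\psi_f\psi_g$. Note also that $\psi_{y^a}(t)=(1-at)_+$.

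Our aim is to find all the values of $\mu$. Brenner \cite{Br} gave the first local ring with irrational Hilbert-Kunz multiplicity. Monsky \cite{Mtr} had earlier shown that a conjecture about $x^3+y^3+xyz$ yields hypersurfaces with transcendental multiplicity when $p=2$. Truong \cite{Tr} has proved that conjecture, and has exhibited a hypersurface over $\mathbb{Z}/2$ whose multiplicity and $F$-signature are transcendental. Das, Landsittel and Pham \cite{DLP} obtained transcendental multiplicities of primary ideals in graded domains over uncountable algebraically closed fields of odd characteristic. Our results, Theorems \ref{main1} and \ref{main2}, are proved independently of these. We do take from \cite{Mtr} the idea of using auxiliary summands to turn a sequence of colengths into a special value of its generating function. The plan of writing arbitrary digits, or the output of a Turing machine, into a normalized dimension has a precedent in the work of Austin \cite{Au} and Grabowski \cite{Gr} on $\ell^2$-Betti numbers.

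The first lemma is a simple instance of the integral formulas of \cite{Me}.

\begin{lemma}
\label{pair}
If $f$ and $g$ are in disjoint sets of variables, $\mu(f+g)=\int_0^1\psi_f'\psi_g'\dif t$.
\end{lemma}

\begin{proof}
The corank of $T$ on $\delta_a\otimes\delta_b$ is $\min(a,b)$. So its corank on $V_q(f+g)$ is $\sum_{j=0}^{q-1}n_j(f)n_j(g)$, where $n_j=\rk T^j-\rk T^{j+1}$ counts the blocks of size $>j$. After normalization this is the integral of a product of difference quotients of $\psi_f$ and $\psi_g$. These are bounded, and converge almost everywhere to the derivatives.
\end{proof}

\begin{corollary}
\label{cont}
Suppose $g$ and $g^*$ are in $\m$ and do not involve $u$ or $v$. Then $\mu(uv+g)=2-2\int_0^1\psi_g\dif t$. If $g\equiv g^*$ modulo $\m^{[q]}$, then $|\mu(uv+g)-\mu(uv+g^*)|\le 2/q$.
\end{corollary}

\begin{proof}
Use $\psi_{uv}=(1-t)^2$ and integrate by parts. The formula also holds for $g=0$, if we take $\psi_0=0$ on $(0,1]$. For the second assertion note that $\psi_g$ and $\psi_{g^*}$ decrease from $1$ to $0$ and agree at each $j/q$.
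\end{proof}

\begin{lemma}
\label{absorb}
Let $W$ be an $F[T]$-module and $r$ a power of $p$.
\begin{enumerate}
\item[(a)] $W\otimes\delta_r$ has one block $\delta_{ar}$ for each Jordan block of size $a$ of $T^r$ on $W$, and no other blocks. So the relative rank of $T^j$ on $W\otimes\delta_r$ is obtained from that on $W$ by linear interpolation between multiples of $r$.
\item[(b)] If $T^rW=0$ and $W$ has a block $\delta_r$, then the fraction of $\dim W^{\otimes l}$ accounted for by blocks $\delta_r$ tends to $1$ as $l\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=T\otimes1+1\otimes T$. Then $W\otimes\delta_r=W[U]/(U^r-T^r)=F[U]\otimes_{F[U^r]}W$, where $U^r$ acts on $W$ as $T^r$. This gives (a). In particular $\delta_a\otimes\delta_r$ is a sum of copies of $\delta_r$ when $a\le r$. So in (b) the complementary fraction is at most $(1-r/\dim W)^l$.
\end{proof}

Write $\psi^{[q]}$ for the function that agrees with $\psi$ at each $j/q$ and is affine in between. The next proof is a syzygy calculation of the kind studied in \cite{Te}.

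\begin{lemma}
\label{dickson}
Let $P>1$ be a power of $p$ and $D=x^Py-xy^P$. If $g$ does not involve $x$ or $y$, then
\[
\psi_{g+D}=\sum_{i\ge1}(P^2-1)P^{-2i}\,\psi_g^{[P^i]}.
\]
\end{lemma}

\begin{proof}
Let $r<q$ be powers of $P$, and suppose $r\le j\le Pr$. When $l$ is a power of $P$, $D$ divides $D_l=x^ly-xy^l$. So $(x^q,y^q,D^j)$ has the syzygies
\[
\left(y^{Pr},\,-x^{Pr},\,-D_{q/(Pr)}^{Pr}/D^j\right)
\quad\text{and}\quad
\left(y^rD^{j-r},\,-x^rD^{j-r},\,-(D_{q/r}/D)^r\right).
\]
These are independent, and their degrees $m_1=q+Pr$ and $m_2=q-Pr+(P+1)j$ add up to $2q+(P+1)j$. They are therefore a basis of the syzygy module. The resulting free resolution shows that the colength of the ideal is
\[
\tfrac12\left(m_1^2+m_2^2-2q^2-(P+1)^2j^2\right)=P^2r^2+(P+1)(q-Pr)j.
\]
Now take second differences in $j$. We find that the blocks of $V_q(D)$ other than $\delta_1$ are the $\delta_r$ with $1<r<q$ a power of $P$, and that $\delta_r$ occurs $(P^2-1)r$ times. When $r=q/P^i$ these copies account for the fraction $(P^2-1)P^{-2i}$ of the dimension. The blocks $\delta_1$ account for the rest, namely $\sum_{P^i\ge q}(P^2-1)P^{-2i}$. Lemma \ref{absorb}(a) now gives the identity at each $j/q$, and continuity gives it everywhere.
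\end{proof}

\section{Quadrics}
\label{s2}

Let $Q_k=u_1v_1+\cdots+u_kv_k$. The monomials $1$, $u^i$ and $v^i$ generate the blocks of $V_q(uv)$. So this module has one block $\delta_q$, and two blocks $\delta_a$ for each $a$ with $0<a<q$.

\begin{lemma}
\label{limit}
$\mu(Q_1)=2$, and $\mu(Q_k)\to1$ as $k\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{absorb}(b), $\psi_{Q_k}(j/q)\to 1-j/q$ for all $j$ and $q$. As the $\psi_{Q_k}$ are monotone, their integrals tend to $\frac12$. Apply Corollary \ref{cont}.
\end{proof}

Now fix $k\ge2$. Write $Q$ for $Q_k$ and $S$ for $F[[u_1,v_1,\ldots,u_k,v_k]]$. If $I\subset S$ has finite colength and $0\le j\le q$, let $\psi^I(j/q)$ be $q^{-2k}$ times the rank of $Q^j$ on $S/I^{[q]}$. For functions on $[0,1]$, the sign $\equiv$ will mean that the two sides differ by an affine function with rational coefficients.

\begin{lemma}
\label{mf}
$\psi^I\equiv\gamma\psi_Q$ for some rational $\gamma$ depending on $I$.
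\end{lemma}

\begin{proof}
We may extend $F$ to its algebraic closure. We use Kn\"orrer's periodicity theorem (\cite{Kn}; see \cite{So} for arbitrary characteristic). It says that sending a matrix factorization $(\Phi,\Psi)$ of $g$ to the factorization of $g+uv$ with first matrix $\left(\begin{smallmatrix}u&\Phi\\ \Psi&-v\end{smallmatrix}\right)$ gives a bijection between the classes of non-trivial indecomposable factorizations. For $u_1v_1$ these classes are $(u_1,v_1)$ and $(v_1,u_1)$. So the first matrices of the indecomposable factorizations of $Q$ are $(1)$, $(Q)$, and two matrices $\Phi_\pm$ of linear forms. The $\Phi_\pm$ have size $2^{k-1}$ and are interchanged by $u_1\leftrightarrow v_1$.

Put $t=j/q$. Multiplication by $Q^t$ and by $Q^{1-t}$ on the free $S$-module $S^{1/q}$ is a factorization of $Q$ whose class is fixed by $u_1\leftrightarrow v_1$. So the matrix of $Q^t$ is equivalent to the sum of $n_0$ copies of $(1)$, $n_1$ copies of $(Q)$ and $n_2$ copies of $\Phi_+\oplus\Phi_-$. Comparing ranks modulo $\m$, sizes, and orders of determinants, we get
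\[
n_0=q^{2k}\psi_Q(t),\qquad n_0+n_1+2^kn_2=q^{2k},\qquad 2n_1+2^kn_2=2tq^{2k}.
\]
Thus each $n_i/q^{2k}$ is a fixed rational combination of $1$, $t$ and $\psi_Q(t)$. Finally $q^{2k}\psi^I(t)$ is the rank of our matrix modulo $I$. This is a combination of the $n_i$ with integer coefficients depending only on $I$.
\end{proof}

For the rest of the paper $R\ge3$ is a power of $p$, $P=R^2$, $\tau=R/(P-1)$, and $m>1$ is a power of $P$. Note that $0<\tau<1$ and $(R+\tau)/P=\tau$.

\begin{definition}
\label{psia}
For $1\le a\le m$, $I_a$ is the ideal $(u_1^m,v_1^m,\ldots,u_{k-1}^m,v_{k-1}^m,u_k^m,v_k^a)$, and $\psi_{(a)}(j/mq)$ is the relative rank of $Q^j$ on $S/I_a^{[q]}$. In particular $\psi_{(m)}=\psi_Q$.
\end{definition}

\begin{lemma}
\label{selfsim}
\begin{enumerate}
\item[(a)] $\psi_Q$ is strictly convex.
\item[(b)] $\psi_{(a)}(t/m)\equiv\gamma_{(a)}\psi_Q(t)$, with $\gamma_{(a)}$ rational and positive.
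\item[(c)] For $0\le i<P$, $\psi_Q((i+t)/P)\equiv\gamma_i\psi_Q(t)$, with $\gamma_i$ rational and positive. Furthermore $\sum\gamma_i\le1/P$.
\item[(d)] If $\ell$ is affine with rational coefficients, $\int_0^\tau\psi_Q'\,\ell\dif t$ is rational.
\end{enumerate}
\end{lemma}

\begin{proof}
With $T$ acting as $Q$, $S/I_a^{[q]}$ is a tensor product of $k$ factors. The first is $V_{mq}(u_1v_1)$, and each of the others has a block $\delta_1$, spanned by $u_i^{mq-1}$. So blocks of every size $\le mq$ occur, and all the second differences of $\psi_{(a)}$ are positive. Hence $\psi_{(a)}$ is convex and is affine on no interval; $a=m$ gives (a).

Next, $\psi_{(a)}(t/m)=\psi^{I_a}(t)/\dim(S/I_a)$. Also flatness of Frobenius gives $\psi_Q((i+t)/P)=P^{-2k}\psi^I(t)$, where $I=(\m^{[P]}:Q^i)$. So Lemma \ref{mf} yields the congruences in (b) and (c), and strict convexity makes the constants positive. If $\psi_Q'$ increases by $\Delta$ on $(0,1)$, then it increases by $P\gamma_i\Delta$ on $(i/P,(i+1)/P)$. Thus $\sum\gamma_i\le 1/P$.

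By (c), the numbers $(1-\gamma_R)\psi_Q(\tau)$ and $(1-P^{-1}\sum\gamma_i)\int_0^1\psi_Q$ are rational. It follows that $\int_0^{R/P}\psi_Q$ is rational, and then that $(1-\gamma_R/P)\int_0^\tau\psi_Q$ is rational. The factors in parentheses are non-zero, and integration by parts gives (d).
\end{proof}

The next lemma lets us pass from $\psi_{(1)}$ to $\psi_{(m)}$ in small steps.

\begin{lemma}
\label{tune}
Given $\epsilon>0$ there are polynomials $G_0,G_1,\ldots$ and rational probability vectors $\pi^{(l)}=(\pi^{(l)}_1,\ldots,\pi^{(l)}_m)$ with $\psi_{G_l}=\sum_a\pi^{(l)}_a\psi_{(a)}$, such that:
\begin{enumerate}
\item[(a)] $G_l=Q_{k-1}+u_kg_l$, where $g_l\in\m$ is in new variables and $g_0=y^m$.
\item[(b)] $\pi^{(0)}=(1,0,\ldots,0)$, and $\pi^{(l)}\to(0,\ldots,0,1)$ as $l\to\infty$.
\item[(c)] $|\pi^{(l+1)}_a-\pi^{(l)}_a|<\epsilon$ for all $l$ and $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
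Let $E_1,E_2,\ldots$ be products of $\nu$ variables each, all these variables being distinct. Set $g_l=y^m+E_1+\cdots+E_l$ and $W_l=V_m(E_1)^{\otimes l}$. Let $\pi^{(l)}_a$ be the fraction of $\dim W_l$ accounted for by blocks $\delta_a$.

Now $V_{mq}(y^m)$ is a sum of copies of $\delta_q$. And $V_{mq}(E_1+\cdots+E_l)$, with the operator $T^q$, is a sum of copies of $W_l$. By Lemma \ref{absorb}(a), $V_{mq}(g_l)$ is made up of blocks $\delta_{aq}$, which account for the fraction $\pi^{(l)}_a$ of its dimension. Each such block contributes a copy of $S/I_a^{[q]}$ to $V_{mq}(G_l)$. This gives the formula for $\psi_{G_l}$.

Since $E_1^{m-1}\notin\m^{[m]}$, Lemma \ref{absorb}(b) gives (b). Adding $E_{l+1}$ changes each power of $E_1+\cdots+E_l$ by a multiple of $E_{l+1}$. So it changes the relative rank $r_j$ of the $j$th power by at most $(1-1/m)^\nu$. As $\pi_a=a(r_{a-1}-2r_a+r_{a+1})$, (c) holds when $\nu$ is large.
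\end{proof}

\section{The power series attached to a sequence of matrices}
\label{s3}

From now on $q=P^e$ with $e\ge 0$, and $b=(q-1)/(P-1)$. Let $A=F[[x_1,\ldots,x_n]]$ and $A_{mq}=A/\m^{[mq]}$. If $c$ is a column vector, $c^{[P]}$ is the vector of $P$th powers of its entries.

\begin{definition}
\label{rec}
A sequence $M_1,M_2,\ldots$ of $r$ by $r$ matrices over $A$ is recurrent of order $s\ge1$ if there are vectors $c_0,c_1,\ldots$ in $A^s$, and matrices $\varphi,M^{(1)},\ldots,M^{(s)}$ over $A$, with
\[
c_{e+1}=\varphi\, c_e^{[P]}\quad(e\ge0),\qquad M_e=\sum_i c_{e,i}M^{(i)}\quad(e\ge1).
\]
The sequence is polynomial if $c_0$, $\varphi$ and the $M^{(i)}$ have polynomial entries. We write $\rk M_e$ for the rank of $M_e$ acting on $A_{mq}^r$.
\end{definition}

We shall build a power series $h$ for which $\psi_h$ depends on the $M_e$ only through their ranks. The first step puts $\rk M_e$ into the highest non-zero power of an operator.

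\begin{lemma}
\label{edge}
Given such a sequence, there is a power series $f$ in $N=n+s+2r+1$ variables with the following properties. For $e\ge0$, $f^{b+1}$ is in $\m^{[mq]}$. For $e\ge1$, the rank of $f^b$ on $V_{mq}(f)$ is
\[
\rho_e=m^{s+2r}\left(m(mq)^n+2\rk M_e\right).
\]
If the sequence is polynomial then $f$ is a polynomial.
\end{lemma}

\begin{proof}
Take new variables $y_0,\ldots,y_s,\ y_1',\ldots,y_r',\ y_1'',\ldots,y_r''$, and let $\Pi$ be their product. Let $E$ be the ring of Laurent polynomials over $A$ in these variables, modulo the $A$-span of the monomials having some exponent $\ge0$. Then $E$ is an $A[y,y',y'']$-module, it is free over $A$, and the $P$th power map passes to it. Put $\bar c_e=c_e-c_0$ and $\Theta_0=y_0^{1-m}$. For $e\ge1$ put
\[
\Theta_e=y_0^{1-m}+\sum_{i=1}^s\frac{\bar c_{e,i}}{y_i}+\sum_{i,j}\frac{(M_e)_{ij}}{y_i'y_j''}.
\]
Since $c_{e+1}=c_1+\varphi\,\bar c_e^{[P]}$, we have $\Theta_{e+1}=\Theta_1+\sum_i\bar c_{e,i}^{\,P}\Lambda_i$ for all $e\ge0$. Here the $\Lambda_i$ are fixed $A$-linear combinations of $1/y_1,\ldots,1/y_s$ and the $1/(y_j'y_l'')$. Set
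\[
f_0=\Pi^{P-1}\Big(y_0^{(m-1)P}\Theta_1+\sum_{i=1}^s y_i^P\Lambda_i\Big)\in A[y,y',y''].
\]

We claim that $f_0\cdot(\Theta_e/\Pi)^P=\Theta_{e+1}/\Pi$ in $E$. Multiply out the left side. If the first summand of $f_0$ is paired with a term of $\Theta_e^P$ other than $y_0^{(1-m)P}$, then $y_0$ has exponent at least $(m-1)(P-1)-1\ge0$. If the summand containing $\Lambda_i$ is paired with a term other than $(\bar c_{e,i}/y_i)^P$, then $y_i$ has exponent at least $P-2\ge0$. These products vanish in $E$, and the remaining ones add up to $\Theta_{e+1}/\Pi$. By induction,
\[
f_0^{\,b}\cdot(\Theta_0/\Pi)^q=\Theta_e/\Pi .
\]

Let $V$ be the quotient of $A_{mq}[y,y',y'']$ by $y_0^{mq}$ and the $q$th powers of the other new variables. In $E\otimes_AA_{mq}$ the element $(\Theta_0/\Pi)^q$ generates a copy of $V$. So $f_0^{\,b}V$ is isomorphic to the submodule generated by $\Theta_e/\Pi$. Since $y_1^2$ divides $f_0$ and kills $\Theta_e/\Pi$, we get $f_0^{\,b+1}V=0$. When $e\ge1$ the submodule is spanned over $A_{mq}$ by
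\[
\frac{\Theta_e}{\Pi},\qquad \frac{y_0^{-l}}{\Pi}\ \ (0\le l\le m-2),\qquad
\sum_j\frac{(M_e)_{ij}}{y_j''\,\Pi}\ \ (1\le i\le r),\qquad
\sum_i\frac{(M_e)_{ij}}{y_i'\,\Pi}\ \ (1\le j\le r).
\]
It is thus the direct sum of $A_{mq}^m$, the row module of $M_e$ and the column module of $M_e$. The last two have the same dimension, because $A_{mq}$ is self-dual. So $\dim f_0^{\,b}V=m(mq)^n+2\rk M_e$.

Finally let $f$ be obtained from $f_0$ by replacing each new variable other than $y_0$ by its $m$th power. Then $V_{mq}(f)$ is a sum of $m^{s+2r}$ copies of $V$, with $T$ acting as $f_0$.
\end{proof}

The lower powers of $f$ are not under control. We next cut them away.

\begin{definition}
\label{defh}
With $f$ as in Lemma \ref{edge} and $D$ as in Lemma \ref{dickson},
\[
h=y^{m/\tau}\left(z^{m(R-1)}+f+D\right),
\]
where $y$, $z$ and the two variables of $D$ are new. Also $\chi(x)=x(1-x/\tau)$ for $0\le x\le\tau$, and $\chi(x)=0$ for all other real $x$.
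\end{definition}

Since $m/\tau=m(P-1)/R$ is an integer $>m$, $h$ is in $\m^{[m]}$.

\begin{theorem}
\label{psih}
There is a rational $\kappa$, depending only on $P$ and $m$, such that
\[
\psi_h(t)=(1-mt/\tau)_+(1-\kappa t)+\lambda\sum_{e\ge1}\rho_e\,q^{-N-4}\chi(mqt-Rb),
\]
where $\lambda=(P^2-1)(R-2)m^{-N-2}$.
\end{theorem}

\begin{proof}
Let $g=z^{m(R-1)}+f$. Since $\psi_h=(1-mt/\tau)_+\psi_{g+D}$, we need $\psi_{g+D}$ only on $[0,\tau/m]$.

Fix $e\ge1$, and put $V=V_{mq}(f)$ and $a=(q-1)/(R-1)=Rb+b$. Then $V_{mq}(z^{m(R-1)})$ consists of $m(R-2)$ blocks $\delta_a$ and $m$ blocks $\delta_{a+1}$. The cokernel of $T^j$ on $V\otimes\delta_a$ is $V[U]/(U^j,(U-f)^a)$. As $f^{b+1}V=0$,
\[
(U-f)^a=\pm\binom ab f^b\,U^{Rb}+\text{terms of higher degree in }U.
\]
Furthermore $\binom ab\equiv1\pmod p$, because $(1+x)^a=\prod_{0\le i<2e}(1+x^{R^i})$ and $b=\sum_{0\le i<e}R^{2i}$. So the cokernel has dimension $j\dim V$ if $j\le Rb$, and $j\dim V-\rho_e$ if $j=Rb+1$. With $\delta_{a+1}$ in place of $\delta_a$ the dimension is $j\dim V$ for all $j\le Rb+1$. Now $q\tau=Rb+\tau<Rb+1$. Hence on $[0,\tau/m]$,
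\[
\psi_g^{[mq]}(t)=1-m(R-1)t+m(R-2)\rho_e\,(mq)^{-N-1}(mqt-Rb)_+ .
\]

The case $e=0$ of Lemma \ref{edge} shows that $g$ is in $\m^{[m]}$. So when $P^i\le m$, $\psi_g^{[P^i]}(t)=1-P^it$ on $[0,\tau/m]$. Substitute these formulas into Lemma \ref{dickson}. The affine terms add up to $1-\kappa t$ with $\kappa$ rational. For the other terms, use
\[
(1-mt/\tau)_+(mqt-Rb)_+=q^{-1}\chi(mqt-Rb).\qedhere
\]
\end{proof}

\begin{corollary}
\label{integral}
For $1\le a\le m$ there are rational numbers $K_a$ and $K_a'>0$, depending only on $k$, $P$, $m$ and $N$, with
\[
\int_0^{1/m}\psi_{(a)}'\psi_h'\dif t=K_a-K_a'\sum_{e\ge1}\rho_e\left(\gamma_RP^{-N-3}\right)^e.
\]
\end{corollary}

\begin{proof}
Since $\rho_e\le(mq)^N$, the series of Theorem \ref{psih} may be differentiated and integrated term by term. By parts (b) and (d) of Lemma \ref{selfsim}, the term $(1-mt/\tau)_+(1-\kappa t)$ contributes a rational number $K_a$. All $e$ digits of $Rb$ in base $P$ are equal to $R$. So parts (b) and (c) give
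\[
\psi_{(a)}\left(\frac{Rb+x}{mq}\right)\equiv\gamma_{(a)}\gamma_R^e\,\psi_Q(x).
\]
As $\chi'$ has integral $0$, the function $\chi(mqt-Rb)$ contributes $mq\,\gamma_{(a)}\gamma_R^eJ$, where $J=\int_0^\tau\psi_Q'(x)(1-2x/\tau)\dif x$. This $J$ is rational by (d), and negative because $\psi_Q'$ is strictly increasing. Take $K_a'=-\lambda m\gamma_{(a)}J$.
\end{proof}

\section{Matrices with prescribed ranks}
\label{s4}

In this section $A=F[[X_1,X_2,Y_1,Y_2,U_1,U_2,Z]]$. We fix a power $L$ of $P$ with $L<m$, and set $d=Lq$ and $O=F[Z]/Z^{mq}$. The following device packs a large matrix over $O$ into a $2$ by $2$ matrix over $A$. If $C=(C_{ij})_{0\le i,j\le d}$ has entries in $F[[Z]]$, let
\begin{gather*}
\widetilde C=\sum_{i,j}C_{ij}X_1^iX_2^{d-i}Y_1^jY_2^{d-j},\qquad
\theta(C)=(U_1U_2)^{mq-1}(X_1X_2Y_1Y_2)^{mq-1-d}\,\widetilde C,\\
\Gamma_X=(X_1X_2U_1U_2)^{mq-d}(X_1U_2-X_2U_1)^{d-1}.
\end{gather*}
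Define $\Gamma_Y$ in the same way, with $Y_1,Y_2$ replacing $X_1,X_2$.

\begin{lemma}
\label{pack}
The rank of $M(C)=\left(\begin{smallmatrix}\Gamma_X&0\\ \theta(C)&\Gamma_Y\end{smallmatrix}\right)$ on $A_{mq}^2$ is $\frac23(mq)^3(2d^3+d)$ plus the rank of $C$ on $O^{d+1}$.
\end{lemma}

\begin{proof}
The rank is $\rk\Gamma_X+\rk\Gamma_Y$ plus the rank of the map $\ker\Gamma_X\to\operatorname{coker}\Gamma_Y$ induced by $\theta(C)$. Each of $\rk\Gamma_X$ and $\rk\Gamma_Y$ is $(mq)^3$ times the rank of $T^{d-1}$ on $V_d(uv)\otimes V_d(uv)$. When $i,j\le d$, the image of $(x+y)^{d-1}$ in $F[x,y]/(x^i,y^j)$ has as basis the $x^l(x+y)^{d-1}$ with $0\le l<i+j-d$. Summing $(i+j-d)_+$ over pairs of blocks of $V_d(uv)$ gives $(2d^3+d)/3$.

Since $\operatorname{coker}\Gamma_Y$ is dual to $\ker\Gamma_Y$, the remaining rank is that of a bilinear form on $\ker\Gamma_X\times\ker\Gamma_Y$. This form sends $(\xi,\eta)$ to the coefficient of the socle monomial of $A_{mq}$ in $\theta(C)\xi\eta$. Both kernels are graded by degree in $U_1,U_2$, and $\theta(C)$ kills $U_1$ and $U_2$. So we may restrict to $\xi$ and $\eta$ not involving $U_1$ or $U_2$.

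Now $(X_1U_2-X_2U_1)^{d-1}=\sum_{i<d}(X_1U_2)^i(X_2U_1)^{d-1-i}$. Hence such a $\xi$ is in $\ker\Gamma_X$ if and only if every $\xi X_1^iX_2^{d-1-i}$ lies in $(X_1^d,X_2^d)$, that is, if and only if $\xi\in(X_1,X_2)^d$. Likewise the condition on $\eta$ is that $\eta\in(Y_1,Y_2)^d$. For reasons of degree the form involves only the components $\sum\xi_iX_1^{d-i}X_2^i$ of $\xi$ and $\sum\eta_jY_1^{d-j}Y_2^j$ of $\eta$, where $\xi_i$ and $\eta_j$ are arbitrary elements of $O$. Its value is the coefficient of $Z^{mq-1}$ in $\sum\xi_iC_{ij}\eta_j$. So it has the same rank as $C$.
\end{proof}

\begin{definition}
\label{auto}
An automatic map $\sigma$ with $s$ states is a sequence of partially defined maps $\sigma_e$ of $\{0,\ldots,q-1\}$ into itself, $e\ge1$, together with a deterministic automaton with $s$ states having the following property. When the automaton reads the $e$ pairs of base $P$ digits of $i$ and $j$, leading digits first, it accepts precisely when $j=\sigma_e(i)$. We write $\cyc_e$ for the number of cycles of $\sigma_e$.
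\end{definition}

For each $s\geq 1$ there is an \emph{empty} automatic map, in which no state accepts and every $\cyc_e$ is $0$. The passage from automata to Frobenius recurrences in the next proof is the familiar one from Christol's theorem \cite{Ch}.

\begin{lemma}
\label{ranks}
Let $\varepsilon_1,\varepsilon_2,\ldots$ be integers in $[0,L]$, and $\sigma$ an automatic map with $s$ states. There is a recurrent sequence of $4$ by $4$ matrices over $A$, of order $s+5$, with
\[
\rk M_e=H(e,q)-mq(1-1/P)(\varepsilon_e+\cyc_e).
\]
Here $H$ is a polynomial with rational coefficients, of degree $6$ in $q$, depending only on $P$, $L$ and $m$. If all but finitely many $\varepsilon_e$ are $0$, the sequence is polynomial.
\end{lemma}

\begin{proof}
We take $M_e=M(C)\oplus M(C')$ for two matrices $C$ and $C'$ depending on $e$.

Write $\varepsilon_e=\sum_{0\le\nu<L}\varepsilon_{\nu,e}$ with each $\varepsilon_{\nu,e}$ equal to $0$ or $1$. Let $n_\nu$ be the $p$-adic integer $1+(P-1)\sum_{e\ge1}\varepsilon_{\nu,e}P^e$. Put $\zeta=1+Z^{m/P}$, so that $\zeta^{n_\nu}$ is defined in $F[[Z]]$. Let $C$ be diagonal, with entry $\zeta^{n_\nu+i}-1$ in position $\nu+Li$ for $0\le\nu<L$ and $0\le i<q$, and with entry $0$ in position $d$.

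The corank of $\zeta^l-1$ on $O$ is $(m/P)\gcd(l,Pq)$. For fixed $\nu$ the $n_\nu+i$ run through the residues modulo $q$. The non-zero residues contribute
\[
(m/P)\sum_{0<l<q}\gcd(l,q)=(m/P)(1-1/p)\,q\,e\log_pP
\]
to the corank of $C$. The digit of $P^e$ in the base $P$ expansion of $-n_\nu$ is $(P-1)(1-\varepsilon_{\nu,e})$. So the one remaining $i$ has $n_\nu+i\equiv(1-\varepsilon_{\nu,e})q$ modulo $Pq$, and it contributes $mq/P+mq(1-1/P)\varepsilon_{\nu,e}$.

Next let $B$ be the $q$ by $q$ matrix with $B_{ij}=1$ if $j=\sigma_e(i)$, and $B_{ij}=0$ otherwise. Let $C'$ be $Z^{mq/P}(1-B)$, extended by zero rows and columns. The kernel of $1-B$ consists of the functions that take equal values at $i$ and $\sigma_e(i)$ and that vanish where $\sigma_e$ is undefined. It has dimension $\cyc_e$. So $C'$ has rank $mq(1-1/P)(q-\cyc_e)$, and Lemma \ref{pack} gives the formula for $\rk M_e$.

It remains to check recurrence. Multiplying a solution of $c_{e+1}=\varphi c_e^{[P]}$ by $g^{q-1}$ gives a solution of the recurrence with matrix $g^{P-1}\varphi$. In particular $g^{q-1}$ satisfies a recurrence of order $1$. Each of $\Gamma_X$, $\Gamma_Y$ and the monomial factor in the definition of $\theta$ has the form $g_0g^{q-1}$, with $g_0$ and $g$ polynomials independent of $e$. Writing $x=X_1Y_1$ and $y=X_2Y_2$ we have
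\begin{align*}
\widetilde C&=\Big(\sum_\nu\zeta^{n_\nu}x^\nu y^{L-\nu}\Big)(y^L-\zeta x^L)^{q-1}-\Big(\sum_\nu x^\nu y^{L-\nu}\Big)(y^L-x^L)^{q-1},\\
\widetilde{C'}&=Z^{mq/P}\,y^{d-q+1}\Big((y-x)^{q-1}-\sum_{\omega\text{ accepting}}c_{e,\omega}\Big).
\end{align*}
Here $c_{e,\omega}$ is the sum of $X_1^iX_2^{q-1-i}Y_1^jY_2^{q-1-j}$ over the pairs $(i,j)$ of $e$-digit numbers that lead the automaton to the state $\omega$. Reading one more pair of digits gives
\[
c_{e+1,\omega'}=\sum X_1^iX_2^{P-1-i}Y_1^jY_2^{P-1-j}\,c_{e,\omega}^P,
\]
the sum being over the states $\omega$ and the pairs of digits $(i,j)$ that take $\omega$ to $\omega'$. The factor $Z^{mq/P}y^{d-q+1}$ is again of the form $g_0g^{q-1}$. So we need one coordinate for each of $\Gamma_X$ and $\Gamma_Y$, two for $\theta(C)$, and $s+1$ for $\theta(C')$. All the data are polynomials except perhaps the $\zeta^{n_\nu}$. When almost all $\varepsilon_e$ vanish the $n_\nu$ are positive integers, and these too are polynomials.
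\end{proof}

Let $h(\varepsilon,\sigma)$ be the power series that Definition \ref{defh} attaches to this sequence. In this case $N=7+(s+5)+8+1=s+21$.

\begin{theorem}
\label{formula}
Let $w=\gamma_RP^{-s-23}$. There are rational numbers $\alpha_a$ and $\beta_a>0$, $1\le a\le m$, depending only on $k$, $P$, $s$, $L$ and $m$, with the following property. If $\psi_G=\sum\pi_a\psi_{(a)}$, and $G$ shares no variables with $h(\varepsilon,\sigma)$, then
\[
\mu(G+h(\varepsilon,\sigma))=\sum_a\pi_a\Big(\alpha_a+\beta_a\sum_{e\ge1}(\varepsilon_e+\cyc_e)w^e\Big).
\]
\end{theorem}

\begin{proof}
Since $\psi_h$ vanishes on $[1/m,1]$, Lemma \ref{pair} expresses $\mu(G+h)$ in terms of the integrals of Corollary \ref{integral}. By Lemmas \ref{edge} and \ref{ranks}, $\rho_e$ is a fixed rational polynomial in $e$ and $q$, of degree $7$ in $q$, minus a fixed positive rational multiple of $q(\varepsilon_e+\cyc_e)$. Summing the polynomial against $(\gamma_RP^{-N-3})^e$ gives a rational number, while $q(\gamma_RP^{-N-3})^e=w^e$.
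\end{proof}

What matters in Theorem \ref{formula} is that $w$ is independent of $L$ and $m$. So we may allow the digits $\varepsilon_e$ a range that is large compared with $1/w$.

\section{Realization results}
\label{s5}

\begin{lemma}
\label{center}
Suppose that $1<\alpha<2$ and that $\alpha$ is none of the $\mu(Q_k)$. Given $P$ and $s$, one can find $L$, $m$, a polynomial $G$ as in Lemma \ref{tune}, integers $0<U<W$ with $4W\le L$, and rational numbers $\alpha^*$, $\beta^*$ with $|\alpha-\alpha^*|<\beta^*$, such that
\[
\mu(G+h(\varepsilon,\sigma))=\alpha^*+\beta^*\sum_{e\ge1}(\varepsilon_e+\cyc_e-2W)(U/W)^e
\]
for all $\varepsilon$ and all $\sigma$ with $s$ states. If $\alpha$ is computable, there is an algorithm that finds these data from $P$ and $s$.
\end{lemma}

\begin{proof}
By Lemma \ref{limit} there is a $k\ge2$ with $\mu(Q_k)<\alpha<\mu(Q_{k-1})$. Write the $w$ of Theorem \ref{formula} as $U/W$, and take $L\ge4W$. Then take $m>L$ so large that $2/m$ is less than the distance from $\alpha$ to each of $\mu(Q_k)$ and $\mu(Q_{k-1})$.

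Let $h^*$ be the power series obtained from $\varepsilon_e=2W$ and the empty automatic map. Put $\alpha_a^*=\alpha_a+2W\beta_aw/(1-w)$. Since $h^*$ and $u_ky^m$ are in $\m^{[m]}$, Theorem \ref{formula} and Corollary \ref{cont} give
\[
\alpha_m^*=\mu(Q_k+h^*)<\alpha<\mu(Q_{k-1}+u_ky^m+h^*)=\alpha_1^*.
\]
Apply Lemma \ref{tune} with a small $\epsilon$. The numbers $\sum_a\pi_a^{(l)}\alpha_a^*$ then start at $\alpha_1^*$, tend to $\alpha_m^*$, and move in steps smaller than $\min\beta_a$. So for some $l$ the sum is at distance less than $\min\beta_a$ from $\alpha$. Call it $\alpha^*$, and set $G=G_l$ and $\beta^*=\sum_a\pi_a^{(l)}\beta_a$.

For the last assertion, note that $k$, and a bound beyond which $2/m$ is small enough, depend only on $\alpha$ and may be built into the algorithm. The proofs of Lemmas \ref{mf} and \ref{selfsim}, Corollary \ref{integral} and Theorem \ref{formula} calculate $w$ and the $\alpha_a$, $\beta_a$ from ranks of explicit finite matrices. The $\pi^{(l)}$ are calculated in the same way. Rational approximations to $\alpha$ then suffice to find an $l$ satisfying the required strict inequality.
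\end{proof}

\begin{lemma}
\label{digits}
Let $w=U/W$ as above, and suppose $|x|\le1$. Put $n_0=0$, and for $e\ge1$ let $n_e$ be any integer within $1$ of $xw^{-e}/U$. Then the integers $d_e=Un_e-Wn_{e-1}+2W$ lie in $[0,4W]$, and $\sum_{e\ge1}(d_e-2W)w^e=x$.
\end{lemma}

\begin{proof}
$Un_e$ is within $U$ of $xw^{-e}$, and $Wn_{e-1}$ is within $W$ of the same number. This gives the bound. The sum of the first $e$ terms of the series telescopes to $Un_ew^e$, which tends to $x$.
\end{proof}

\begin{theorem}
\label{main1}
Let $p$ be any prime. Every real number $\alpha\ge1$ is the Hilbert-Kunz multiplicity of a power series over $\mathbb{Z}/p$.
\end{theorem}

\begin{proof}
A variable has multiplicity $1$, and multiplying a power series by a new variable adds $1$ to its multiplicity. So we may assume that $1<\alpha<2$, and that $\alpha$ is none of the $\mu(Q_k)$. Use Lemma \ref{center} with $s=1$ and any $P$, and Lemma \ref{digits} with $x=(\alpha-\alpha^*)/\beta^*$. If $\varepsilon_e=d_e$ and $\sigma$ is empty, then $\mu(G+h(\varepsilon,\sigma))=\alpha$.
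\end{proof}

\begin{corollary}
\label{cor1}
For each $p$:
\begin{enumerate}
\item[(a)] Every number in $[0,1]$ is the $F$-signature of a ring $F[[x_1,\ldots,x_n]]/(g)$.
\item[(b)] Every real $\alpha\ge1$ is the Hilbert-Kunz multiplicity of a strongly $F$-regular complete intersection with residue field $F$.
\item[(c)] There is a single $n$ such that all sufficiently large real numbers are Hilbert-Kunz multiplicities of elements of $F[[x_1,\ldots,x_n]]$.
\end{enumerate}
\end{corollary}

\begin{proof}
In a reduced complete Gorenstein local ring with perfect residue field, the $F$-signature is $e_{HK}(J)-e_{HK}(J:\m)$ for any parameter ideal $J$; see \cite{HL}. Each $\alpha$ in $(1,2]$ has been realized by a power series $u_1v_1+g$ with $g\in\m^2$ in other variables. Let $J$ be generated by $u_1-v_1$ and those other variables. Then $J$ has colength $2$, so the $F$-signature is $2-\alpha$. Since a regular ring has $F$-signature $1$, we get (a).

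For (b) we may assume $\alpha>1$. Choose $r$ with $\alpha^{1/r}<2$, and take the completed tensor product of $r$ copies of our hypersurface with multiplicity $\alpha^{1/r}$. Its multiplicity is $\alpha$. Its $F$-signature is positive, as free summands multiply under tensor product. So it is strongly $F$-regular by \cite{AL}.

For (c) fix the data of Lemma \ref{center} and let $x$ run over $[-1,1]$. This realizes the whole interval $[\alpha^*-\beta^*,\alpha^*+\beta^*]$ in a fixed set of variables. By the associativity formula, $\mu(fg)=\mu(f)+\mu(g)$ for $f$ and $g$ in these variables. And an additive semigroup of positive reals that contains an interval contains a half-line.
\end{proof}

We turn to polynomials. The error term $O(q^{n-2})$ of Section \ref{s1} shows that the multiplicity of a polynomial over $F$ is a computable number. So here some hypothesis on $\alpha$ is needed.

\begin{definition}
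\label{sublinear}
A real number $\alpha$ is computable in sublinear space if there is a Turing machine that, given $n$ in unary, prints in binary an integer within $1$ of $2^n\alpha$, using $o(n)$ cells of work tape. The read-only input tape and the write-only output tape are not counted.
\end{definition}

We use two standard facts about space. Sums, iterated products and integer quotients of integers can be computed in space logarithmic in the length of the input \cite{HAB}. And computations whose outputs have polynomial length can be composed, at the cost of adding their space bounds and a logarithmic term; one recomputes each intermediate digit when it is wanted.

\begin{lemma}
\label{machine}
There is an algorithm that attaches to the description of any Turing machine $\mathcal M$ numbers $P$ and $s$, and an automatic map with $s$ states, with the following property. Suppose that for each $e\ge 1$, given in unary, $\mathcal M$ halts with an integer $d_e\ge0$ on its work tape. Suppose also that the $d_e$ are bounded and that $\mathcal M$ uses $o(e)$ work cells. Then $\cyc_e\le d_e$ for all $e$, with equality for large $e$.
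\end{lemma}

\begin{proof}
Construct a one-tape machine $\mathcal M'$ that is confined to $e$ cells. One track of its tape is never altered, and holds an $e$-bit number $\nu$. On the other tracks $\mathcal M'$ imitates $\mathcal M$ on input $e$. It rejects if it runs out of room, and otherwise accepts precisely when $\nu<d_e$. Writing the state of $\mathcal M'$ into the scanned cell, we view its configurations as words of length $e$ in a finite alphabet $\Sigma$. Add one more track holding a clock, that is, an $e$-digit number in base $|\Sigma|$.

Define $\sigma_e$ on the resulting words as follows. A non-halting configuration goes to the next configuration, and the clock advances by $1$, provided the clock does not overflow. An accepting configuration goes to the initial configuration with the same $\nu$, and the clock is set to $0$. In all other cases $\sigma_e$ is undefined. A finite automaton reading two words in parallel can check this relation. For it only has to check that the words are well formed, and then to verify either a local change together with the addition of $1$, or a resetting. Choose $P\ge|\Sigma|^2$, and identify the letters with some of the digits in base $P$.

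Because of the clock, every cycle of $\sigma_e$ includes a resetting. So every cycle is the accepting run of $\mathcal M'$ for some $\nu$. Conversely an accepting run repeats no configuration, so that the clock does not overflow, and it gives one cycle. Hence $\cyc_e$ is the number of $\nu<2^e$ that $\mathcal M'$ accepts. This is at most $d_e$, and is $d_e$ when $e$ is large.
\end{proof}

\begin{theorem}
\label{main2}
Let $p$ be any prime. If $\alpha\ge1$ is computable in sublinear space, then $\alpha$ is the Hilbert-Kunz multiplicity, at the origin, of a polynomial over $\mathbb{Z}/p$.
\end{theorem}

\begin{proof}
As before we may assume that Lemma \ref{center} applies to $\alpha$. By Kleene's recursion theorem \cite[Section 6.1]{Si}, a Turing machine may begin by writing out its own description. So there is a machine $\mathcal M$ that acts as follows on input $e$.
\begin{enumerate}
\item[(1)] It writes out its description, and computes the $P$, $s$ and $\sigma$ that Lemma \ref{machine} attaches to it.
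\item[(2)] It computes the data that Lemma \ref{center} attaches to $P$ and $s$.
\item[(3)] It computes the $d_e$ of Lemma \ref{digits} for $x=(\alpha-\alpha^*)/\beta^*$, using a fixed rule for the choice of the $n_e$.
\end{enumerate}
Steps (1) and (2) terminate whatever the description is. They do not depend on $e$, and so use bounded space. In step (3), $n_e$ and $n_{e-1}$ are obtained from approximations to $\alpha$ with $O(e)$ bits, together with powers of $U$ and $W$, by a bounded number of arithmetic operations on $O(e)$-bit integers. So $\mathcal M$ uses $o(e)$ work cells, and $0\le d_e\le4W$.

Put $\varepsilon_e=d_e-\cyc_e$. By Lemma \ref{machine} these integers lie in $[0,L]$ and almost all of them are $0$. So $G+h(\varepsilon,\sigma)$ is a polynomial, by Lemmas \ref{ranks} and \ref{edge}. By Lemmas \ref{center} and \ref{digits} its multiplicity is $\alpha^*+\beta^*x=\alpha$.
\end{proof}

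\begin{corollary}
\label{cor2}
For each $p$, the numbers $\pi$ and $\exp(1)$, and all real algebraic numbers $\ge1$, are Hilbert-Kunz multiplicities of polynomials over $\mathbb{Z}/p$. So is the number $\sum_{n\ge0}\binom{2n}{n}^2/2^{16n}$ of \cite{Mtr}. The multiplicities of polynomials over $\mathbb{Z}/p$ generate a field of infinite transcendence degree over $\mathbb{Q}$, and so do their $F$-signatures.
\end{corollary}

\begin{proof}
To get $n$ bits of an algebraic number one needs $O(\log n)$ steps of Newton's method, each carried out to $O(n)$ bits. The standard facts above show that this takes space polynomial in $\log n$. Summing $O(n)$ terms of a series gives the same conclusion for $\pi=4\arctan\frac12+4\arctan\frac13$, for the number of \cite{Mtr}, and for $\exp(x)$ with $x$ real algebraic. So Theorem \ref{main2} applies to all the numbers listed, and to $\exp(\sqrt\ell)$ for each prime $\ell$. These last numbers are algebraically independent by the Lindemann-Weierstrass theorem. For the $F$-signatures, translate them by integers into $(1,2)$ and argue as in Corollary \ref{cor1}(a).
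\end{proof}

Thus for power series the set of Hilbert-Kunz multiplicities is exactly $[1,\infty)$. For polynomials it contains every $\alpha\ge1$ that is computable in sublinear space, and contains only computable numbers; we have not determined it exactly.

\end{document}
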